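\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{defin}[theo]{Definition}
\newtheorem{ex}[theo]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\dem}{\noindent{\bf Proof: }}
\newcommand{\fin}{\hfill$\square$\medskip}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

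\title{\Large Rigidity of the compactifications of Hilbert modular surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Let $F$ be a real quadratic field and $\mathfrak{o}$ its ring of integers. The two real embeddings of $F$ make $\PSL_2(\mathfrak{o})$ a lattice in $G=G_1\times G_2=\PSL_2(\R)^2$, which acts on the product $\HH$ of two upper half-planes. By a {\it Hilbert modular group} we mean a subgroup $\Gamma$ of $G$ having a conjugate commensurable with $\PSL_2(\mathfrak{o})$, for some $F$. Torsion is allowed. A property holds for {\it almost all} $\Gamma$ if it fails for only finitely many conjugacy classes, all fields $F$ being taken together.

Put $X=\Gamma\backslash\HH$. Let $X^*$ be its minimal compactification, $Y$ the minimal resolution of $X^*$, and $D\subset Y$ the reduced divisor above the cusps. When $Y$ is of general type, it has a minimal and a canonical model:
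$$X\hookrightarrow X^*\longleftarrow Y\longrightarrow Y^{\min}\longrightarrow Y^{\mathrm{can}}.$$

We prove that, with finitely many exceptions, these surfaces have no moduli: {\it for almost all $\Gamma$, the surface $Y$ is of general type and $Y^{\min}$ is rigid} (Theorem \ref{main}). This applies in particular to the full group $\PSL_2(\mathfrak{o})$, for all but finitely many $F$.

\medskip
The rigidity of smooth compact irreducible quotients of $\HH$ goes back to Matsushima and Shimura \cite{MS}, following Calabi and Vesentini \cite{CV}. For non-compact quotients such methods control the deformations of the pair $(Y,D)$ (see \cite{Pe}), but a deformation of $Y$ need not carry $D$ along. In dimension at least three the cusps are rigid, by Freitag and Kiehl \cite{FK}, and the Koecher principle extends to $\mathrm{H}^1$, by Lan \cite{Lan}. Both facts fail for surfaces. The cusps have many deformations \cite{Na}, and small discriminants give K3 and elliptic surfaces \cite{HV}, which do move. The fundamental group is of no help, since $Y$ is simply connected for $\PSL_2(\mathfrak{o})$ \cite[Ch.~IV]{vdG}. Lists of rigid surfaces of general type can be found in \cite{BC} and \cite{SU}.

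Our main tool is a vanishing theorem of Nadel type for line bundles whose curvature may be slightly negative in one direction. Positivity is replaced by the spectral gap of $\Gamma$. To apply it we need a weight with strong poles at the cusps and elliptic points. For $\PSL_2(\mathfrak{o})$ these points stay close to one another however large the discriminant is, and we show that they can do so only along a few totally geodesic discs. Plurisubharmonic functions supported near cusps and special points were used for volume estimates by Bakker and Tsimerman \cite{BT1,BT2}, after Hwang and To. The idea that neighbouring special points lie on a special curve is taken from \cite{BT1}.

One consequence concerns the arithmetic toroidal compactifications of level $\Gamma_1(\mathfrak{c},\mathfrak{n})$ constructed by Rapoport \cite{Ra} and Dimitrov \cite{Di} (Corollary \ref{level}). Our arguments use compactness, and we do not determine the finite list of exceptions.

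\medskip
After some reminders we prove the vanishing theorem. We then study the discs just mentioned and construct the weight. This gives a substitute for the Koecher principle in degree one, from which rigidity follows.

\section{Hilbert modular surfaces.}

A reference for this part is \cite[Ch.~I and II]{vdG}. We write $z=(z_1,z_2)$, $z_j=x_j+iy_j$, and let $d$ be the maximum of the two hyperbolic distances. Put
$$\omega_j=-\ddb\log y_j=\frac{i\,dz_j\wedge d\bar z_j}{4y_j^2},\qquad \omega=\omega_1+\omega_2,\qquad dV=\omega_1\wedge\omega_2 .$$

\noindent{\bf The group $\Gamma$.}
After conjugation $\Gamma\subset\PGL_2(F)$, so both projections of $\Gamma$ are injective. For $\gamma\in\Gamma$ the number $\tau(\gamma)=\mathrm{tr}(\gamma)^2/\det(\gamma)$ lies in $\mathfrak{o}$. Hence
\begin{equation}\label{gap}
\text{$\gamma$ is unipotent if both conjugates of $\tau(\gamma)-4$ lie in $(-1,1)$.}
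\end{equation}
The stabilizer of a point of $\HH$ is cyclic of order at most $12$ and acts freely outside that point. The point is called {\it elliptic} if this group is non-trivial.

We shall use two classical theorems. The inverse image of $\Gamma$ in $\SL_2(F)$ contains a principal congruence subgroup \cite{Se}. A lattice of $G$, or of $\PSL_2(\R)$, is contained in only finitely many lattices \cite{Wa}.

\smallskip
\noindent{\bf The cusps.}
Let $\cC\in\mathbb{P}^1(F)$ be a cusp. In coordinates in which $\cC=\infty$, the translations of $\Gamma$ form a lattice $M\subset\R^2$, whose non-zero vectors have non-zero coordinates. Let $(\mu_k)_{k\in\Z}$ be the successive points of $M$ on the boundary of the convex hull of $M\cap\R_{>0}^2$. Two consecutive ones form a basis of $M$, and
$$\mu_{k-1}+\mu_{k+1}=b_k\mu_k,\qquad b_k\geq 2 .$$
The vertices of the convex hull are the $\mu_k$ with $b_k\geq3$; they always exist. Near $\cC$, the surface $Y$ is the quotient by an infinite cyclic group of a neighbourhood of a chain of curves $D_k$ in the corresponding torus embedding. We compute on this covering.

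For $\xi$ in the dual lattice put $q^\xi=e^{2\pi i\langle\xi,z\rangle}$. This function has order $\langle\xi,\mu_k\rangle$ along $D_k$. We write $\Theta$, $\Omega$, $K$ for the tangent, cotangent and canonical bundles. The fields $\partial_\lambda=\lambda_1\partial/\partial z_1+\lambda_2\partial/\partial z_2$, $\lambda\in\C^2$, generate $\Theta(-\log D)$. At a general point of $D_k$ one obtains $\Theta$ by adding $q^{-\xi}\partial_{\mu_k}$, with $\langle\xi,\mu_k\rangle=1$.

The depth of $z$ in the cusp is measured by the following function of $y$, which does not depend on the coordinates:
$$s_\cC(z)=\max_{\nu\in M\setminus\{0\}}\ \min\big(y_1/|\nu_1|,\,y_2/|\nu_2|\big).$$

\begin{lemma}\label{shimizu}{\rm(Shimizu)}
If $\gamma\in\Gamma$ does not fix $\cC$, then $d(z,\gamma z)\geq2\log s_\cC(z)$.
\end{lemma}

\dem Let $c_1,c_2$ be the lower left entries of $\gamma$, normalized to have determinant $1$. Its commutator with the translation by $\nu$ has traces $2+c_j^2\nu_j^2$, the two conjugates of an element of $\mathfrak{o}$. Thus $|c_1c_2\nu_1\nu_2|\geq1$. Since $\im(\gamma z)_j/y_j\leq(c_jy_j)^{-2}$, one of these two ratios is at most $s_\cC(z)^{-2}$.\fin

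\noindent{\bf Short elements.}
Let $S_R(z)=\{\gamma\in\Gamma\mid d(z,\gamma z)\leq R\}$, and let $\Gamma_R(z)$ be the group it generates. A subgroup of $\Gamma$ is {\it elementary} if it is virtually solvable. Otherwise both its projections are Zariski dense.

\begin{lemma}\label{elem}
Let $R\geq 1$ and assume that $\Gamma_R(z)$ is elementary. If it contains a unipotent element $\neq1$, it fixes a unique cusp and has no torsion. Otherwise its torsion elements $\neq 1$ have in all $O(R^2)$ fixed points within distance $R$ of $z$, with an absolute constant.
\end{lemma}

\dem Two unipotent elements with different fixed points generate a non-elementary group, whence the first assertion. Suppose that two torsion elements have different fixed points. They do not commute, so each projection of $\Gamma_R(z)$ is a non-abelian elementary group containing a rotation. It therefore preserves a geodesic, and its rotations are half-turns centred on this geodesic. All the fixed points thus lie in one flat. The product of two half-turns translates the flat by twice the vector joining their centres, so by (\ref{gap}) these centres are uniformly separated.\fin

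\section{A vanishing theorem.}

The bundle $\Omega$ on $\HH$ is the orthogonal sum of the line bundles $\Omega_j=\cO\,dz_j$, where $|dz_j|=2y_j$. The curvature $2\omega_j$ of $\Omega_j$ is degenerate, so the usual $L^2$ estimates leave no room for a weight. The aim of this part is to show that there is some room nevertheless.

\begin{theo}\label{vanishing}
There is an absolute constant $\varepsilon\in(0,1)$ with the following property. Let $\Gamma$ be a Hilbert modular group. Let $\psi:\HH\to[-\infty,\infty)$ be continuous, $\Gamma$-invariant, bounded above and locally integrable, with $\ddb\psi\geq-\varepsilon\omega$. Let $\beta$ be a $\Gamma$-invariant $\db$-closed $(2,1)$-form with values in $\Omega$, such that $\int_X|\beta|^2e^{-\psi}dV<\infty$. Then $\beta=\db\sigma$ for a $\Gamma$-invariant form $\sigma$ with $\int_X|\sigma|^2e^{-\psi}dV<\infty$.
\end{theo}

The arithmetic input is the strong spectral gap. Give $\Gamma\backslash G$ its invariant probability measure. There are a compact set $Q\subset G_2$ and a constant $C$, independent of $F$ and $\Gamma$, such that
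\begin{equation}\label{spectral}
\Big\|f-\int f\Big\|_2\leq C\max_{h\in Q}\|h\cdot f-f\|_2\qquad\text{for all }f\in L^2(\Gamma\backslash G).
\end{equation}
Indeed $\Gamma$ is a congruence group, and the bound of Gelbart and Jacquet \cite{GJ} keeps the complementary series of $G_2$ occurring in $L^2(\Gamma\backslash G)$ uniformly away from the trivial representation (see also \cite{KS}). The same holds for $G_1$.

\begin{lemma}\label{apriori}
There is an absolute constant $\varepsilon_1\in(0,1)$ with the following property. Let $\Gamma$ be torsion-free, and let $\psi$ be smooth and bounded on $X$, with $\ddb\psi\geq-\varepsilon_1\omega$. Then, for the weight $e^{-\psi}$, every smooth compactly supported $(2,1)$-form $\alpha$ on $X$ with values in $\Omega_1$ satisfies
$$\|\db\alpha\|^2+\|\db^*\alpha\|^2\geq\varepsilon_1\|\alpha\|^2.$$
\end{lemma}

\dem Otherwise there are counterexamples $(\Gamma_n,\psi_n,\alpha_n)$ for constants $\varepsilon_n\to0$. We omit the index $n$ when we can, and write $\langle f\rangle$ for the mean of a function on $X$.

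\smallskip
\noindent{\it An almost closed form.}
Write $\alpha=\eta\wedge\omega$, with $\eta=\eta'+\eta''$, $\eta'=f\,dz_1\otimes dz_1$ and $\eta''$ a multiple of $dz_2\otimes dz_1$. Let $T=i\{\eta,\eta\}$ be the semipositive $(1,1)$-form obtained by pairing with the weighted metric of $\Omega_1$. The Bochner--Kodaira identity (see \cite[Ch.~VII]{De}) reads
$$\|\db\alpha\|^2+\|\db^*\alpha\|^2=\|\db\eta\|^2+\int_X(2\omega_1+\ddb\psi)\wedge T .$$
Moreover $|\db^*\alpha|=|\nabla'\eta|$, where $\nabla'$ is the $(1,0)$ part of the exterior Chern derivative. As $\omega_1\wedge T=|\eta''|^2dV$, we get
$$\|\db\eta\|^2+2\|\eta''\|^2\leq2\varepsilon_n\|\eta\|^2,\qquad\|\nabla'\eta\|^2\leq\varepsilon_n\|\eta\|^2 .$$
Put $\rho=|\eta'|^2=|f|^2(2y_1)^4e^{-\psi}$ and normalize $\langle\rho\rangle=1$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{closed}
\langle|dT|\rangle\to0,\qquad\langle|T-\rho\,\omega_1|\rangle\to0,\qquad\langle|\db\eta|^2\rangle\to0 .
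\end{equation}

\noindent{\it Equidistribution.}
Fix a test function $\phi\geq0$ on $\HH$ of integral $1$. The function $\rho_\phi(g)=\int_\HH\rho(gz)\phi(z)dV$ on $\Gamma\backslash G$ has mean $1$. A vector field $V$ coming from $G_2$ satisfies $\iota_V\omega_1=0$, so the Lie derivative of $\phi\,dV$ along $V$ is $\omega_1\wedge d(\phi\,\iota_V\omega_2)$. Integrating along paths in $G_2$ gives, for $h\in Q$,
$$(\phi\circ h^{-1}-\phi)\,dV=\omega_1\wedge d\kappa_h,$$
where the $1$-forms $\kappa_h$ are bounded in $C^1$ and supported in a fixed compact set. By Stokes' formula,
$$\rho_\phi(gh)-\rho_\phi(g)=\int_\HH g^*(\rho\,\omega_1-T)\wedge d\kappa_h-\int_\HH g^*(dT)\wedge\kappa_h .$$
Thus $\|h\cdot\rho_\phi-\rho_\phi\|_1\to0$ by (\ref{closed}), uniformly for $h\in Q$. Since $(\sqrt s-\sqrt{s'})^2\leq|s-s'|$, we may apply (\ref{spectral}) to $\sqrt{\rho_\phi}$, and we find that $\|\rho_\phi-1\|_1\to0$.

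Consider also the two non-negative functions of $g$
$$\int_\HH\phi\,g^*(\ddb\psi+\varepsilon_n\omega)\wedge\omega\qquad\text{and}\qquad\int_\HH\phi\,g^*|\db\eta|^2\,dV .$$
The first has mean $2\varepsilon_n$: integrate by parts and note that the mean of $g\mapsto\psi(gz)$ does not depend on $z$. The mean of the second tends to $0$. Let $\phi$ run through a countable dense family. A diagonal argument gives $g_n\in G$ such that, after pulling back by $g_n$, we have on $\HH$
$$\rho_n\to1,\qquad\ddb\psi_n+\varepsilon_n\omega\to0,\qquad|\db f_n|^2e^{-\psi_n}\to0,$$
weakly as measures.

\smallskip
\noindent{\it The local contradiction.}
Fix a Euclidean ball $U\Subset\HH$. The function $\psi_n-\varepsilon_n\log(y_1y_2)$ is plurisubharmonic, and the mass of its $\ddb$ near $\overline U$ tends to $0$. On $U$ it is therefore equal to $p_n+2\re h_n$, with $h_n$ holomorphic and $p_n\to0$ in $L^1(U)$. By H\"ormander's estimate on $U$ there are holomorphic functions $\tilde f_n$ with $\int_U|f_ne^{-h_n}-\tilde f_n|^2e^{-p_n}\to0$. Hence
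$$|\tilde f_n|^2e^{-p_n}\to(2y_1)^{-4}\quad\text{weakly on }U.$$
The $p_n$ are locally uniformly bounded above, so a subsequence of the $\tilde f_n$ converges locally uniformly to a holomorphic function $\tilde f$. Moreover $e^{-p_n}\to1$ in $L^1_{\mathrm{loc}}$, as is the case for any sequence of plurisubharmonic functions tending to $0$ in $L^1$ \cite{DK}. So $|\tilde f|^2=(2y_1)^{-4}$. This is impossible, because $\log y_1$ is not pluriharmonic.\fin

\noindent{\bf Proof of Theorem \ref{vanishing}: }
Take $\varepsilon=\varepsilon_1/2$. We may pass to a torsion-free normal subgroup of finite index and average afterwards. By symmetry we may assume that $\beta$ has values in $\Omega_1$. Richberg's theorem gives smooth functions $\psi_m$ on $X$ with $|\psi_m-\max(\psi,-m)|\leq1$ and $\ddb\psi_m\geq-\varepsilon_1\omega$. As $X$ is complete, Lemma \ref{apriori} and the standard Hilbert space argument \cite[Ch.~VIII]{De} give solutions of $\db\sigma_m=\beta$ with
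$$\int_X|\sigma_m|^2e^{-\psi_m}dV\leq\frac{e}{\varepsilon_1}\int_X|\beta|^2e^{-\psi}dV .$$
A weak limit of the $\sigma_m$ is the required form.\fin

\section{Small discs.}

In this part we describe the places where $\Gamma_R(z)$ is not elementary.

\begin{defin}
A {\rm disc} $\DD\subset\HH$ is the graph of an isometry of the upper half-plane. Up to $G$ it is either $\{z_2=z_1\}$ (holomorphic) or $\{z_2=-\bar z_1\}$ (antiholomorphic). We denote by $\Lambda$ its stabilizer in $\Gamma$. The {\rm type} of $\DD$ is the $G$-conjugacy class of the pair $(\DD,\Lambda)$.
\end{defin}

By Goursat's lemma, a non-elementary subgroup of $\Gamma$ which is not Zariski dense in $G$ stabilizes exactly one disc.

\begin{prop}\label{finite}
Let $R>0$.

{\rm(i)} For almost all $\Gamma$, none of the groups $\Gamma_R(z)$ is Zariski dense in $G$.

{\rm(ii)} There are constants $n_0,r_0$ and a finite set $\mathcal{T}_R$ of types, each with $\Lambda\backslash\DD$ of finite area, such that the following holds for all $\Gamma$. If $\Gamma_R(z)$ is neither elementary nor Zariski dense, then $\#S_R(z)\leq n_0$, and the disc stabilized by $\Gamma_R(z)$ has type in $\mathcal{T}_R$ and lies within distance $r_0$ of $z$.
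\end{prop}

\dem Suppose that $\Gamma_R(z)$ is not elementary. It fixes no cusp, so $s_\cC(z)\leq e^{R/2}$ for all $\cC$, by Lemma \ref{shimizu}. Conjugate so that $z=(i,i)$. Then (\ref{gap}) shows that $\Gamma$ meets trivially a neighbourhood of $1$ depending only on $R$. This gives $n_0$. On words of length at most $3$ in $S_R(z)$, the values of $\tau$ are integers of degree at most $2$ with bounded conjugates, so they lie in a finite set. An absolutely irreducible tuple in $\SL_2(\R)$ is determined up to $\GL_2(\R)$-conjugacy by the traces of such words. Hence $S_R(z)$ is conjugate to one of finitely many sets $S\subset G$. Neither projection of $S$ fixes a point at infinity, so the points moved by at most $R$ by all of $S$ form a compact set. This gives $r_0$.

Fix $S$, and let $\Gamma\supset S$. Let $\Delta\subset\SL_2(\R)^2$ be generated by the squares of the lifts of the elements of $\langle S\rangle$. Its image has finite index in $\langle S\rangle$. Let $\mathcal{Q}$ be the $\Q$-algebra spanned by $\Delta$. In coordinates where $\Gamma\subset\PGL_2(F)$ we have $\Delta\subset\SL_2(F)$ and $F\mathcal{Q}=\mathrm{M}_2(F)$. So $\mathcal{Q}=\mathrm{M}_2(F)$ if $\langle S\rangle$ is Zariski dense, and $\mathcal{Q}$ is a quaternion algebra over $\Q$ otherwise. In both cases $\Delta$ is a Zariski dense subgroup of an arithmetic subgroup of the simply connected $\Q$-group $\mathcal{Q}^1$ of elements of norm one.

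By the strong approximation theorem \cite{We,No}, the closure of $\Delta$ in $\mathcal{Q}^1(\mathbb{A}_f)$ is compact and open. The rational points of this closure form a congruence subgroup $\Delta^\sharp$, which depends only on $S$. The inverse image of $\Gamma$ in $\SL_2(F)$ is open, hence closed, for the congruence topology, so it contains $\Delta^\sharp$. In the dense case $\Gamma$ thus contains a fixed lattice of $G$. In the other case $\Lambda$ contains a fixed lattice of $\PSL_2(\R)$. Either way there are finitely many possibilities.\fin

Fix $R$, and call a disc {\it small} if its type lies in $\mathcal{T}_R$. At a cusp $\cC$ of $\Lambda$ we use {\it standard coordinates}: $\cC=\infty$, the disc is $\{z_2=z_1\}$ or $\{z_2=-\bar z_1\}$, and $M\cap\Lambda$ is generated by $\nu=(1,1)$ or $(1,-1)$ respectively. The vector $\nu$ is primitive in $M$. We put $w=z_1-z_2$.

Let $r\geq1$ and $H\geq3$. The {\it core} of $\DD$ is the set of points within distance $r$ of $\DD$ which satisfy $y_1\leq2H$ at every cusp of $\Lambda$. It is compact modulo $\Lambda$ and contains the point $(i,i)$ of each standard system. If $\DD$ is holomorphic, its {\it spike} at $\cC$ is
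$$\{y_1\geq H,\ |w|\leq H,\ |\im w|\leq H/3\}.$$
Let $W(\DD)$ be the union of the core and of the spikes, if any. It contains $\DD$ when $\DD$ is holomorphic.

\begin{prop}\label{sep}
Let $r,H,L$ be given. For almost all $\Gamma$ and every small disc $\DD$:

{\rm(i)} $S_L(z)\subset\Lambda$ for all $z$ in the core of $\DD$;

{\rm(ii)} in standard coordinates, $\max_j|\nu'_j|>L$ for all $\nu'\in M\setminus\Z\nu$;

{\rm(iii)} if $\DD$ is holomorphic, the small discs stable under $\nu$ have equations $w=w_l$, where the $w_l$ are real numbers at mutual distances $>L$;

{\rm(iv)} $W(\DD)\cap W(\DD')=\emptyset$ for every other small disc $\DD'$.
\end{prop}

\dem We may increase $L$, so that $L\geq2H$ and $\Lambda$ is generated by $\Lambda\cap S_L(z)$ for every $z$ in the core. By Proposition \ref{finite}(i), we may assume that $\Gamma_{3L}(z)$ is never Zariski dense. For $z$ in the core it contains $\Lambda$, so the disc it stabilizes is $\DD$. This proves (i). It also shows that two distinct small discs have cores at distance $>L$, since otherwise $\Lambda'\subset\Gamma_{3L}(z)=\Lambda$. Now (ii) follows from (i) at the point $(i,i)$, and (iii) follows by looking at the points $(i,i-w_l)$.

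Let $z\in W(\DD)\cap W(\DD')$. It is not in both cores, so we may assume that it lies in the spike of $\DD$ at $\cC$, with $y_1>2H$. The translation $\nu$ moves $z$ by at most $1$. If $z$ were in the core of $\DD'$, then $\nu\in\Lambda'$ by (i), and $y_1$ would be a standard coordinate for $\DD'$ too. This contradicts $y_1>2H$. So $z$ lies in a spike of $\DD'$, with generator $\nu'$. By Lemma \ref{shimizu}, $\nu'$ fixes $\cC$, and the shape of the spikes gives $1/2\leq\nu'_1/\nu'_2\leq2$. Exchanging the two discs if necessary, assume $\nu'_1\geq1$. Then $\nu$ moves the points of $\DD'$ with $y=\nu'$ by at most $2$, so $\nu\in\Lambda'$ and $\nu=\nu'$. Thus $\DD'=\{w=w_l\}$ with $|w_l|\leq2H$, contradicting (iii).\fin

Since $\Lambda$ is generated by elements of bounded displacement at each point of the core, a compact set meets only finitely many cores. By Lemma \ref{shimizu} the cores lie above a compact part of $X$. So there are finitely many small discs modulo $\Gamma$, and the $W(\DD)$ form a locally finite family.

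Let $B\subset Y$ be the closure of the image of the small holomorphic discs, with their elliptic points removed. For such a disc, let $E_\DD$ be the corresponding component of $B$ together with the exceptional curves above the elliptic points of $\DD$.

\begin{prop}\label{curves}
Let $L\geq4$. For almost all $\Gamma$:

{\rm(i)} the $E_\DD$, for $\DD$ modulo $\Gamma$, are disjoint curves with negative definite intersection form, and the germ of $Y$ along $E_\DD$ depends only on the type of $\DD$;

{\rm(ii)} $B$ meets $D$ transversally, at smooth points of $D$, and the number $n_k$ of its points on $D_k$ satisfies $b_k>Ln_k$.
\end{prop}

\dem Take standard coordinates at a cusp of a small holomorphic disc, and write $w(M)=\ell\Z$, with $\ell>0$. The set of the $w_l$ is stable under $\ell\Z$, so $\ell>L$. The vectors of $M\cap\R^2_{>0}$ outside $\Z\nu$ have coordinate sum $>\ell$. Hence $\nu$ is a vertex $\mu_k$ of the convex hull, and $b_k>\ell$. Local coordinates along $D_k$, away from its two nodes, are $(e^{2\pi iz_1},w)$, with $w$ taken modulo $\ell$. In them $B$ is given by $w=w_l$, and $n_k\leq\ell/L$. This proves (ii).

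Complete $\Lambda\backslash\HH$ at the cusps of $\Lambda$ by means of the same coordinates. By Proposition \ref{sep}(iv), distinct small holomorphic discs are disjoint. So the map to $X\cup D$ is injective on the closure of $\Lambda\backslash\DD$ and is a local isomorphism along it. It is therefore an isomorphism on a neighbourhood. The conormal bundle of this curve, in the orbifold sense, is generated by $dw$, which transforms like $dz_1$. It is thus the logarithmic canonical bundle of $\Lambda\backslash\DD$, which has positive degree. This gives (i).\fin

\section{Construction of the weight.}

\begin{prop}\label{weight}
Let $\varepsilon>0$ and $a\geq1$. There exist $R$ and $A_0$ such that, for every integer $A\geq A_0$ and almost all $\Gamma$, there is a continuous $\Gamma$-invariant function $\psi:\HH\to[-\infty,\infty)$, bounded above, with $\ddb\psi\geq-\varepsilon\omega$ and the following singularities.

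{\rm(i)} Near any point $e$ of $\HH$,
$$\psi=a\log\|z-e\|+A\log|w|^2+O(1).$$
The first term is present only if $e$ is elliptic, and the second only if $e$ lies on a small holomorphic disc, of local equation $w=0$.

{\rm(ii)} Near a point of $D$ above $\cC$, at which $B$ has equation $f_B=0$,
$$-8a\,s_\cC-O(1)\leq\psi-A\log|f_B|^2\leq-a\,s_\cC+O(1).$$
\end{prop}

The proof occupies the rest of this part. The constants are chosen in the order $\delta,R,A,H,L$.

\smallskip
\noindent{\bf Truncation.}
Let $\delta>0$ be small. Let $\chi$ be a smooth convex function with $\chi=0$ on $(-\infty,\delta]$, $\chi'=1$ on $[2\delta,\infty)$ and $\chi''\leq2/\delta$. For a plurisubharmonic function $h\leq0$ put $[h]=-\chi(-h)$. It is supported in $\{h\leq-\delta\}$ and differs from $h$ by a constant on $\{h\leq-2\delta\}$. We have $\ddb[h]\geq-\chi''\,i\partial h\wedge\db h$. So, if $h$ is locally Lipschitz with $|\partial h|=O(|h|)$ on $\{-2\delta\leq h\leq-\delta\}$, then
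\begin{equation}\label{trunc}
\ddb[h]\geq-C\delta\,\omega .
\end{equation}
In each use below, $C$ is absolute.

\smallskip
\noindent{\bf Cusps and elliptic points.}
Consider the concave homogeneous function
$$f(y)=\min(y_1,y_2)+\frac{y_1y_2}{y_1+y_2}\leq2\min(y_1,y_2).$$
Let $\varphi_\cC(y)$ be the infimum of the linear forms which dominate $f(y_1/|\nu_1|,y_2/|\nu_2|)$ on $\R^2_{>0}$ for all $\nu\in M\setminus\{0\}$. For fixed $y$, the form $y'\mapsto2s_\cC(y)(y'_1/y_1+y'_2/y_2)$ is one of them, so
$$s_\cC\leq\varphi_\cC\leq4s_\cC .$$
The function $\varphi_\cC$ is concave, homogeneous and non-decreasing in each $y_j$, so that $0\leq y_j\,\partial\varphi_\cC/\partial y_j\leq\varphi_\cC$. Hence (\ref{trunc}) applies to $-\varphi_\cC$ and $-\sqrt{\varphi_\cC}$. It also applies to
$$h_e=\max_j\log\Big|\frac{z_j-e_j}{z_j-\bar e_j}\Big|=\log\tanh\frac{d(z,e)}2 .$$
Summing over all cusps and all elliptic points of $\HH$, put
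$$\psi_0=a\sum_\cC\big([-\varphi_\cC]+[-\sqrt{\varphi_\cC}\,]\big)+a\sum_e[h_e],\qquad R=2\log(5/\delta^2).$$
If $z$ is in the support of a term attached to $\cC$, then $s_\cC(z)\geq\delta^2/4$, and $S_R(z)$ contains a translation $\neq1$ at $\cC$. If $z$ is in the support of $[h_e]$, then $d(z,e)\leq R/2$, and $S_R(z)$ contains the stabilizer of $e$. So the sum is locally finite. By Lemma \ref{elem}, and since $\delta R^2\to0$, we can fix $\delta$ so that $C\delta\leq\varepsilon/2$ and
\begin{equation}\label{psi0}
\ddb\psi_0\geq-\tfrac12\varepsilon\omega\quad\text{near every $z$ with $\Gamma_R(z)$ elementary.}
\end{equation}
For almost all $\Gamma$, Proposition \ref{finite} shows that any other point lies within distance $r_0$ of a small disc, and that $\ddb\psi_0\geq-C_1\omega$ near it, with $C_1=2an_0C\delta$. We shall correct $\psi_0$ along these discs.

\smallskip
\noindent{\bf The function attached to a disc.}
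For $\DD=\{z_2=z_1\}$ put
$$u=\frac{4y_1y_2}{|z_1-\bar z_2|^2}=1-\frac{|w|^2}{|z_1-\bar z_2|^2},\qquad h_\DD=\log(1-u)-8u^{1/4}.$$
For $\DD=\{z_2=-\bar z_1\}$ put $u=4y_1y_2/|z_1+z_2|^2$ and $h_\DD=-8u^{1/4}$. In both cases $u$ is a decreasing function of the distance to $\DD$, and $|\partial\log u|^2=2(1-u)$. Let $P=-\ddb\log u$. Its eigenvalues relative to $\omega$ are $1\pm u$ in the first case and $1,1$ in the second. Thus $i\partial\log u\wedge\db\log u\leq2P$, and $\ddb(-8u^{1/4})\geq u^{1/4}P$. In the first case we also have $\ddb\log(1-u)\geq\omega-P$. In both cases it follows that
$$\ddb h_\DD\geq u^{5/4}\omega .$$
Choose $A_0\geq 1$ so that $A_0u^{5/4}\geq C_1$ and $A_0h_\DD<-2\delta$ within distance $r_0+1$ of $\DD$. For $A\geq A_0$ put $\theta=[Ah_\DD]$. It satisfies (\ref{trunc}), with $C$ independent of $A$, and is supported in the set $N$ of points within some distance $r=r(A)$ of $\DD$.

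\smallskip
\noindent{\bf Narrowing at the cusps.}
The sets $N$ attached to different discs overlap high in the cusps, so $\theta$ has to be modified there. Let $g_0$ be a function on $\C$, equal to $\log|w|^2$ near $0$, smooth elsewhere, and supported in $|w|\leq1/4$. Let
$$g_1(w)=\max(1-\varrho^2,0)^3,\qquad\varrho^2=(\re w)^2+(|\im w|+2/3)^2 .$$
Off the real axis its Laplacian is $12(3\varrho^2-1)\max(1-\varrho^2,0)$. This is non-negative, and bounded below by a positive constant on $|w|\leq1/4$. So for suitable $C',C''$, the function $g=g_0+C'g_1$ is such that $g+C''|\im w|$ is subharmonic. It is supported in $\{|w|\leq1,\ |\im w|\leq1/3\}$. For an antiholomorphic disc take instead $g=0$.

Let $\zeta:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. At each cusp of $\Lambda$, on $N\cap\{y_1>H/2\}$, put
$$\psi_\DD=\zeta(y_1/H)\,\theta+\big(1-\zeta(y_1/H)\big)A\,g(w/H),$$
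and put $\psi_\DD=\theta$ elsewhere. This function is supported in $W(\DD)$. On $N\cap\{y_1>H/2\}$ we have
\begin{equation}\label{loss}
\ddb\psi_\DD\geq-C_2\big(\omega+H^{-1}\,\ddb|y_1-y_2|\big),
\end{equation}
with $C_2$ independent of $H$. Indeed $\theta$ and $\omega$ are invariant under $z\mapsto Hz$, so we may take $H=1$. For $y_1\geq2$ the estimate is the property of $g$ just stated. The remaining region is compact modulo translation by $\nu$. On it $\theta-Ag_0(w)$ is smooth in the holomorphic case, and $g_1$ is a $C^2$ function of $\re w$ and $|y_1-y_2|$.

This loss is covered by the cusp term of $\psi_0$. On $N$ the ratio $y_1/y_2$ lies in a compact interval. For $y$ in the corresponding cone, a supporting linear form of $f$ at $y$ has both coefficients at least some $c>0$. Take $L\geq2/c$. By Proposition \ref{sep}(ii), this form dominates all the functions entering the definition of $\varphi_\cC$. Hence $\varphi_\cC=f$ on this cone. Now the Hessian of $-y_1y_2/(y_1+y_2)$ is at least a constant times $y_1(dy_1/y_1-dy_2/y_2)^2$. That of $-\sqrt f$ is at least $\frac14\sqrt f\,(df/f)^2$, and $df/f$ is a convex combination of $dy_1/y_1$ and $dy_2/y_2$. So, for $y_1\geq1$ in the cone,
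\begin{equation}\label{gain}
\ddb(-f-\sqrt f\,)\geq c'\sqrt{y_1}\,\omega+\tfrac12\,\ddb|y_1-y_2|,\qquad c'>0 .
\end{equation}
Choose $H$ so large that (\ref{gain}) dominates (\ref{loss}), and that $s_\cC>e^{R/2}$ on $N\cap\{y_1>H/2\}$.

\smallskip
\noindent{\bf End of the proof.}
Put $\psi=\psi_0+\sum_\DD\psi_\DD$, the sum being over the small discs. By Proposition \ref{sep}(iv), at most one $\psi_\DD$ is non-zero near a given point $z$. There are three cases.

\noindent-- The point $z$ lies in a region $N\cap\{y_1>H/2\}$ of this disc. By Lemma \ref{shimizu}, the only terms of $\psi_0$ near $z$ are those of $\cC$. So $\psi$ is plurisubharmonic, by (\ref{loss}) and (\ref{gain}).

\noindent-- It does not, and $\Gamma_R(z)$ is elementary. Then (\ref{trunc}) and (\ref{psi0}) give $\ddb\psi\geq-\varepsilon\omega$.

\noindent-- The group $\Gamma_R(z)$ is not elementary. Then $\psi-\psi_0-Ah_\DD$ is constant near $z$, for the disc given by Proposition \ref{finite}. So $\psi$ is plurisubharmonic, by the choice of $A_0$.

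The upper bound on $\psi$ and properties (i) and (ii) can be read from the formulas.\fin

\section{A Koecher principle in degree one.}

Let $R$ be given, and let $\Gamma$ satisfy Proposition \ref{curves}. Let $E\subset Y$ be the union of the following disjoint negative definite curves:

\noindent-- the $E_\DD$, for the small holomorphic discs $\DD$;

\noindent-- the exceptional chains above the other elliptic points;

\noindent-- the maximal chains of curves $D_k$ with $b_k=2$.

Let $Y\to Y'$ be the contraction of $E$ to a normal algebraic space \cite{Ar1}, and put $Y^0=Y\setminus E$. For a point $p$ in the image of $E$, let $\cO_p$ be the henselian local ring, with maximal ideal $\mathfrak{m}$. Let $V_p=Y\times_{Y'}\Spec(\cO_p)$, let $V_p^0$ be the punctured spectrum, and put $g_p=\dim\mathrm{H}^1(V_p,\cO)$. The cohomology of open varieties is always algebraic.

The space $\mathrm{H}^1(Y^0,\Theta)$ is infinite-dimensional as soon as $E\neq\emptyset$. The classes which arise from deformations satisfy the following condition.

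\begin{defin}
A class $v\in\mathrm{H}^1(Y^0,\Theta)$ is {\rm tame} if, for every $p$, the derivation $\cO_p\to\mathrm{H}^1(V_p^0,\cO)$, $f\mapsto v(f)$, has rank at most $g_p$ over $\C$.
\end{defin}

\begin{lemma}\label{poles}
{\rm(i)} There is an effective exceptional divisor $Z_p$ on $V_p$, depending only on the analytic germ of $Y$ along the fibre of $p$, such that the restriction to $V^0_p$ of every tame class comes from $\mathrm{H}^1(V_p,\Theta(Z_p))$.

{\rm(ii)} Let $p$ be the image of a chain $D_{k+1},\dots,D_{k+n}$. Put $\lambda=\mu_{k+1}-\mu_k$, and let $\xi$ be the linear form equal to $1$ on $\mu_k,\dots,\mu_{k+n+1}$. On the covering of $V_p^0$ by the complements of $D_k$ and of $D_{k+n+1}$, a tame class is represented, after completion, by a linear combination of the $q^{-j\xi}\partial_\lambda$, $2\leq j\leq n+1$. One can take $Z_p=(n+1)D_l$, with $n+1\leq3s_\cC(\mu_l)$.
\end{lemma}

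\dem (i) The kernel of the derivation is a subalgebra $\cO'$ of codimension at most $g_p$. The annihilator in $\cO'$ of $\cO_p/\cO'$ is an ideal of $\cO_p$ of codimension at most $m=g_p+g_p^2$, so it contains $\mathfrak{m}^m$. For $f\in\mathfrak{m}^m$ and $f'\in\cO_p$ we get $fv(f')=v(ff')-f'v(f)=0$.

Let $f_1,\dots,f_s$ generate $\mathfrak{m}$. Their differentials generate $\Omega$ on $V_p^0$. So there is an $m'$ such that multiplication on $\Theta$ by any element of $\mathfrak{m}^{m'}$ can be written $\sum\vartheta_i\otimes df_i$, with $\vartheta_i\in\mathrm{H}^0(V_p^0,\Theta)$. Hence $\mathfrak{m}^{m+m'}v=0$. Now $\mathrm{H}^1(V_p^0,\Theta)$ is the second local cohomology group of a finitely generated module, so it is artinian and unchanged by completion. The classes killed by $\mathfrak{m}^{m+m'}$ therefore form a finite-dimensional space. We conclude because $\mathrm{H}^1(V_p^0,\Theta)=\varinjlim_Z\mathrm{H}^1(V_p,\Theta(Z))$.

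(ii) The singularity is $t_1t_2=t_3^{n+1}$, where the $t_i$ are monomials in $q$ and $t_3=q^\xi$. We have $g_p=0$, so $v(t_i)=0$. By the normal sequence $0\to\Theta\to\cO^3\to\cO\to0$ on $V_p^0$, the class $v$ is the coboundary of a function $f$, defined modulo $(t_1,t_2,t_3^n)$. This coboundary is $ft_3^{-n-1}(t_2\,\partial/\partial t_2-t_1\,\partial/\partial t_1)$, and the field in parentheses is a constant multiple of $\partial_\lambda$. This gives the first assertion.

Let $l=k+\lceil n/2\rceil$. Cover $V_p$ by the complements of $D_k\cup\dots\cup D_{l-1}$ and of $D_{l+1}\cup\dots\cup D_{k+n+1}$. On their intersection our cocycles are sections of $\Theta((n+1)D_l)$. Finally the vectors $\mu_l\pm\lceil n/2\rceil\lambda$ have positive coordinates, so $s_\cC(\mu_l)\geq\lceil n/2\rceil\geq(n+1)/3$.\fin

\noindent{\bf Choice of the constants.}
Put $Z_1=\sum_pZ_p$. We want a weight $\psi$ such that the following holds.

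\smallskip
\noindent$(*)$ {\it A local holomorphic section of $\Omega\otimes K$ on $Y\setminus(D\cup E)$ which is square integrable for $\omega$ and $e^{-\psi}$ extends to a section of $\Omega\otimes K(-Z_1)$.}

\smallskip
It is enough to check this at a general point of each component of $D\cup E$. Let $\psi$ be as in Proposition \ref{weight}.

Along $D_k$, with monomial equation $q=0$, we have $y=-\frac1{2\pi}\log|q|\cdot\mu_k+O(1)$. Hence $e^{-\psi}\geq c|q|^{-as/2\pi}$, where $s=s_\cC(\mu_k)\geq1$. Write the section as $(\sigma_1dz_1+\sigma_2dz_2)\otimes(dz_1\wedge dz_2)$. Then $|\sigma_j|^2|q|^{-2-as/2\pi}$ is locally integrable on $Y$. So the section vanishes to order at least $as/4\pi-2$, which is at least $3s$ if $a\geq20\pi$.

Along $B$ the order of vanishing is at least $A$.

Along an exceptional curve $\{f=0\}$ above an elliptic point $e$, we have $\|z-e\|=O(|f|^{1/12})$. The metric $\omega$ and a smooth metric of $Y$ differ by bounded powers of $|f|$. So the order is at least $a/24-C$, and at least $A/12-C$ if $e$ lies on a small holomorphic disc, with $C$ absolute.

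Now take $\varepsilon$ from Theorem \ref{vanishing}. There are finitely many cyclic quotient singularities of order at most $12$. Choose $a\geq20\pi$ large enough for their divisors $Z_p$, and such that the volume form $\|z-e\|^a\,dV$ has bounded density on their resolutions. Proposition \ref{weight} then gives $R$, which fixes the meaning of ``small'' and of $E$. By Proposition \ref{curves}(i) the $E_\DD$ give finitely many germs. Choose $A\geq A_0$ large enough for their divisors $Z_p$. Then $(*)$ holds for almost all $\Gamma$. By Proposition \ref{curves}(ii) we may also assume that $b_k>(A+2)n_k$ for all $k$.

\begin{theo}\label{koecher}
For almost all $\Gamma$, every tame class in $\mathrm{H}^1(Y^0,\Theta)$ is zero.
\end{theo}

\dem Let $Z_2\geq Z_1$ be the divisor with multiplicity $A$ along $B$ and a large multiplicity, depending on $\Gamma$, along the other components of $D\cup E$. By Proposition \ref{weight}, smooth forms on $Y$ with values in $\Omega\otimes K(-Z_2)$ are then square integrable for $\omega$ and $e^{-\psi}$, and their pull-backs to $\HH$ are bounded near the elliptic points.

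Let $\beta$ be such a form, $\db$-closed and of type $(0,1)$. Theorem \ref{vanishing} gives a square integrable solution of $\db\sigma=\beta$. Locally on $Y$ it differs from a smooth solution with values in $\Omega\otimes K(-Z_2)$ by a section to which $(*)$ applies. So $\sigma$ is a smooth section of $\Omega\otimes K(-Z_1)$, and the map
$$\mathrm{H}^1(Y,\Omega\otimes K(-Z_2))\to\mathrm{H}^1(Y,\Omega\otimes K(-Z_1))$$
is zero. By Serre duality, so is $\mathrm{H}^1(Y,\Theta(Z_1))\to\mathrm{H}^1(Y,\Theta(Z_2))$.

Let $v$ be tame. The obstruction to lifting it to $\mathrm{H}^1(Y,\Theta(Z_1))$ lies in $\mathrm{H}^2_E(\Theta(Z_1))$. It can be computed on the $V_p$, and so vanishes by Lemma \ref{poles}. Hence $v$ is the coboundary of a {\it polar part}
$$P\in\mathrm{H}^0\big(Y,\Theta(Z_2)/\Theta(Z_1)\big).$$
On $Y^0$ it is supported on the $D_k$ with $b_k\geq3$. We show that it vanishes there.

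For such a $k$, let $m_k\geq0$ be the least integer such that $P$ is represented, at a general point of $D_k$, by a section of $\Theta(-\log D)(m_kD_k)$. Choose $k$ with $m=m_k$ maximal, and suppose $m\geq1$. Let $x=q^{\xi'}$ be the coordinate on $D_k$ given by $\langle\xi',\mu_k\rangle=0$ and $\langle\xi',\mu_{k+1}\rangle=1$. The leading term of $P$ is $q^{-\xi_0}\partial_{\lambda(x)}$, with $\langle\xi_0,\mu_k\rangle=m$. Here $\lambda(x)$ is a non-zero rational function with values in $\C^2$, or in $\C^2/\C\mu_k$ if $m=1$. Its poles in $\C^\times$ lie on $B$ and have order at most $A$. So its orders $o_0,o_\infty$ at $0$ and $\infty$ satisfy $o_0+o_\infty\leq An_k$. The dominant monomials at the two ends of $D_k$ are $q^{-\xi^+}$ and $q^{-\xi^-}$, with $\xi^+=\xi_0-o_0\xi'$ and $\xi^-=\xi_0+o_\infty\xi'$. Therefore
\begin{equation}\label{ends}
\langle\xi^+,\mu_{k+1}\rangle+\langle\xi^-,\mu_{k-1}\rangle=b_km-o_0-o_\infty\geq b_km-An_k>2m .
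\end{equation}

Let $k'>k$ be the next index with $b_{k'}\geq3$. We claim that $\langle\xi^+,\mu_{k'}\rangle\leq m$. Work at the point of $Y'$ where $D_k$ and $D_{k'}$ meet. There $P$ is represented along $D_k$ by a meromorphic vector field $P_k$, and along $D_{k'}$ by a field $P_{k'}$, both with poles on these two curves only. If $k'=k+1$ we can take $P_k=P_{k'}$. Otherwise $P_k-P_{k'}$ is a cocycle representing $\pm v$, and we can arrange that it has the form given in Lemma \ref{poles}(ii). In both cases the $q$-expansions of $P_k$ and $P_{k'}$ agree at every exponent which takes different values on $\mu_k$ and $\mu_{k'}$. The monomial $q^{-\xi^+}$ occurs in $P_k$. If $\langle\xi^+,\mu_{k'}\rangle>m$, it thus occurs in $P_{k'}$, and $m_{k'}>m$. This proves the claim.

Since $\mu_{k+1}$ lies on the segment $[\mu_k,\mu_{k'}]$, we get $\langle\xi^+,\mu_{k+1}\rangle\leq m$. In the same way $\langle\xi^-,\mu_{k-1}\rangle\leq m$. This contradicts (\ref{ends}). So all the $m_k$ are zero, $P$ vanishes on $Y^0$, and $v=0$.\fin

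\section{Rigidity of the compactifications.}

\subsubsection*{Rigidity of the minimal model.}

\begin{lemma}\label{gt}
For almost all $\Gamma$, the bundle $K_Y$ has a singular metric whose curvature is positive on $Y$ and at least $\omega$ on the smooth locus of $X$. In particular $Y$ is of general type.
\end{lemma}

\dem The volume form $e^\psi dV$ defines a metric on $K$ of curvature $2\omega+\ddb\psi\geq\omega$. Its density in local coordinates of $Y$ is bounded near the general points of $D$ and of the exceptional curves, by the choice of $a$. So its local weights extend to plurisubharmonic functions on $Y$. A line bundle with a positive curvature current which is strictly positive on an open set is big \cite{Bo}.\fin

\begin{theo}\label{main}
For almost all Hilbert modular groups $\Gamma$, the surface $Y$ is of general type and $Y^{\mathrm{can}}$ is an isolated point of the moduli space of surfaces of general type. Thus $Y^{\min}$ is rigid, and every compact complex surface deformation equivalent to a smooth projective model of $X$ is birational to $X$.
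\end{theo}

\dem In a smooth family of surfaces with one fibre of general type, all fibres are of general type and their canonical models define a map to the moduli space of \cite{Gi}. So it is enough to prove the first assertion.

Suppose that a non-constant holomorphic arc passes through the point $Y^{\mathrm{can}}$. After a finite base change it comes from a family of canonical models, and this family has a simultaneous minimal resolution (see \cite{Ar2}). Blowing up sections, we obtain a smooth proper family $\mathcal{Y}$ over a disc with coordinate $t$, whose central fibre is $Y$. Let $\cO_k=\cO_{\mathcal{Y}}/t^{k+1}$. By GAGA these infinitesimal deformations of $Y$ are algebraic. They induce thickenings of the $V_p$, since $V_p\to Y$ is a limit of \'etale maps.

We first show that the formal family is trivial over $Y^0$. Given a trivialization modulo $t^k$, the obstruction to extending it modulo $t^{k+1}$ is a class $v\in\mathrm{H}^1(Y^0,\Theta)$. If $f\in\cO_p$ lifts to $\mathrm{H}^0(V_p,\cO_k)$, then $v(f)=0$. Let $c$ be the codimension of the space of such $f$, and put $\ell_k=\dim\mathrm{H}^1(V_p,\cO_k)$. There is no $\mathrm{H}^2$ on $V_p$. Hence the sequence $0\to\cO_{k-1}\overset{t}{\to}\cO_k\to\cO_0\to0$ gives
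$$\ell_k=\ell_{k-1}-c+g_p,$$
while the surjection $\cO_k\to\cO_{k-1}$ gives $\ell_k\geq\ell_{k-1}$. So $c\leq g_p$, the class $v$ is tame, and $v=0$ by Theorem \ref{koecher}.

The plurigenera are constant in the family. Let $s_0,\dots,s_N$ be relative $5$-canonical forms on $\mathcal{Y}$ lifting a basis of $\mathrm{H}^0(Y,K^5)$. By Bombieri's theorem they map the fibres birationally onto their canonical models. The space $\mathrm{H}^0(Y^0,K^5)$ is finite-dimensional, because $Y^0$ is the complement of a finite set in the normal proper surface $Y'$. So our trivialization turns the $s_i$ into elements of $\mathrm{H}^0(Y^0,K^5)\otimes_\C\C[[t]]$, satisfying the same homogeneous relations. Over an algebraic closure $\mathbb{K}$ of $\C((t))$, they define a rational map $\Phi$ from $Y_{\mathbb{K}}$ to the canonical model of the generic fibre of $\mathcal{Y}$.

The map $\Phi$ is dominant, since its differential has rank two modulo $t$. Its source and target have the same fifth plurigenus, so all $5$-canonical forms of $Y_{\mathbb{K}}$ are pull-backs by $\Phi$. The $5$-canonical map of $Y_{\mathbb{K}}$ is birational and factors through $\Phi$, so $\Phi$ is birational. The generic fibre therefore has canonical model $Y^{\mathrm{can}}_{\mathbb{K}}$, and the arc is constant. This is a contradiction.\fin

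\begin{cor}\label{first}
For almost all $\Gamma$, every first order deformation of $Y'$ is trivial.
\end{cor}

Indeed, all elements of $\cO_p$ lift to such a deformation, so its class on $Y^0$ is tame. It is therefore trivial on $Y^0$, and hence on $Y'$, which is normal.

\subsubsection*{The level $\Gamma_1(\mathfrak{c},\mathfrak{n})$.}

Let $\mathfrak{c}$ be a fractional ideal and $\mathfrak{n}$ an ideal of $\mathfrak{o}$. Let $\Gamma$ be the image in $G$ of the group $\Gamma_1(\mathfrak{c},\mathfrak{n})\subset\SL_2(F)$. Then $X$ is the complex fibre of the moduli space of $\mathfrak{c}$-polarized Hilbert--Blumenthal abelian surfaces with $\mu_{\mathfrak{n}}$-level structure \cite{Di}. Let $\Sigma$ be the fan whose rays, at each cusp, pass through the vertices of the convex hull.

\begin{cor}\label{level}
There is an absolute constant $N_0$ such that, for all $F$, all $\mathfrak{c}$ and all $\mathfrak{n}$ with $\N(\mathfrak{n})\geq N_0$:

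{\rm(i)} $Y$ is minimal of general type, and $Y^{\mathrm{can}}$ is the toroidal compactification attached to $\Sigma$;

{\rm(ii)} $Y^{\mathrm{can}}$ has no non-trivial first order deformation, and neither do the fibres of its arithmetic model in all but finitely many characteristics;

{\rm(iii)} $\dim\mathrm{H}^1(Y,\Theta)$ is the number of components of $D$ with $b_k=2$.
\end{cor}

\dem We have $\tau(\gamma)\equiv4\pmod{\mathfrak{n}}$ on $\Gamma$. Each of the finitely many excluded groups, and each of the finitely many groups $\Lambda$, contains an element with $\tau\neq4$. Elliptic elements have finitely many values of $\tau$, all different from $4$. So for $\N(\mathfrak{n})$ large, $\Gamma$ is not excluded, has no small disc, and has no torsion. Then $\psi$ is finite on $X$, and Lemma \ref{gt} shows that $K_Y$ has positive degree on every curve not contained in $D$. As $K_Y\cdot D_k=b_k-2$, we get (i), with $Y^{\mathrm{can}}=Y'$. Part (ii) follows from Corollary \ref{first} and generic base change for $\mathrm{Ext}^1(\Omega,\cO)$.

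By Burns and Wahl \cite{BW}, $\dim\mathrm{H}^1(Y,\Theta)$ is the number of contracted $(-2)$-curves plus the dimension of the space of locally trivial first order deformations of $Y^{\mathrm{can}}$. This gives (iii).\fin

\subsubsection*{The full modular group.}

\begin{ex}
{\rm Let $\Gamma=\PSL_2(\mathfrak{o})$. For discriminants $29$, $37$ and $41$, the surface $Y$ is a blown-up K3 surface \cite{HV}, so exceptions to Theorem \ref{main} do occur. For large discriminant the diagonal is a small disc, with $\Lambda=\PSL_2(\Z)$. It passes through elliptic points of orders $2$ and $3$, and the corresponding component of $B$ is a rational curve of self-intersection $-\frac16-\frac12-\frac13=-1$. So $Y$ itself is not rigid, since the blown-up point can be moved. Theorem \ref{main} says that, for all but finitely many $F$, moving blown-up points is the only way to deform $Y$.}
\end{ex}

\end{document}
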